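\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Mm}{\mathcal{M}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
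\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\begin{document}

\title[Springer motives and the standard conjectures]{Springer Motives, the Standard Conjectures and Fano Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Grothendieck's Lefschetz standard conjecture, in any characteristic, for all smooth zero loci of expected dimension of globally generated homogeneous vector bundles on flag varieties. Examples are Fano schemes of linear spaces, Hessenberg varieties and quiver Grassmannians. We also prove the Hodge conjecture, in all degrees, for the Fano schemes of a very general complex complete intersection.

These varieties are fibers of Springer maps. Following Eberhardt, we control the motive of such a map through its Steinberg variety, which is cellular even when the fibers are not. This lifts the decomposition theorem and the relative hard Lefschetz theorem to motives. For Fano schemes, we then exclude non-trivial finite monodromy, outside the classical exceptions, by a residue construction based on the Hessian.
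\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field $k$, with hyperplane class $L$. By the hard Lefschetz theorem,
$$L^a\colon H^{d-a}(X)\to H^{d+a}(X)$$
is an isomorphism. Grothendieck's \emph{Lefschetz standard conjecture} predicts that its inverse is induced by an algebraic cycle on $X\times X$. It holds for flag varieties and passes to smooth hyperplane sections, see \cite{Kle68}.

Many classical varieties are instead cut out of a flag variety by a homogeneous vector bundle of higher rank. The basic example is the \emph{Fano scheme} of linear spaces on a complete intersection. Here the bundle is globally generated but not ample, and transcendental cohomology appears outside the middle degree. For such varieties, the conjecture has so far been established one family at a time.

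All these zero loci are fibers of \emph{Springer maps}
$$\mu\colon G\times^PU\to V,$$
where $V$ is a representation of a reductive group $G$ and $U\subset V$ is stable under a parabolic subgroup $P$. Eberhardt \cite{Ebe24} shows that the category generated by the motive $\mu_!\un$ is described by a Hecke algebra of correspondences. The only geometric input is that the fiber square of $\mu$, the Steinberg variety, is cellular. He applies this to representations of Hecke algebras and $p$-adic groups.

We ask what the same Hecke algebra says about algebraic cycles on the fibers of $\mu$.

\subsection{The standard conjectures via Springer motives}
Our first result is that the Hecke algebra contains the inverse Lefschetz operators.
\begin{theorem*}[Theorem \ref{thm:main}, Example \ref{ex:main}]
Let $E$ be a globally generated homogeneous vector bundle on a flag variety over $k$. Let $X$ be the zero scheme of a section of $E$, and assume that $X$ is smooth of the expected dimension $d$. Then the Lefschetz standard conjecture holds for $X$.

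More precisely, the Chow motive of $X$ has a Chow--K\"unneth decomposition $h(X)=\bigoplus_{i=0}^{2d}h^i$ for which $L^a$ induces isomorphisms of Chow motives
$$h^{d-a}\xrightarrow{\ \sim\ }h^{d+a}(a)[2a].$$
\end{theorem*}
The section need not be general, and $E$ need not be completely reducible. In characteristic zero, it follows that all of the standard conjectures hold for these varieties and their products. In particular, homological and numerical equivalence agree on them.

\subsection{The Hodge conjecture for Fano schemes}
We also show that all monodromy invariant classes on $X$ and on $X\times X$ are algebraic. For Fano schemes we go further and determine the Hodge classes.
\begin{theorem*}[Theorems \ref{thm:NL} and \ref{thm:hodge}]
Let $F$ be the Fano scheme of linear spaces of a given dimension on a very general complete intersection $X$ in complex projective space. Then the Hodge conjecture holds for $F$.

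Suppose moreover that $\dim F>0$ and that $X$ is not a quadric, an even-dimensional intersection of two quadrics or a cubic surface. Then every Hodge class on $F$ is restricted from the Grassmannian.
\end{theorem*}
The three exceptions are those of the classical Noether--Lefschetz theorem.

\subsection{Cellularity and formality}
In Section \ref{sec:cellularity} we consider a projective map $\mu$ from a smooth variety whose fiber square $Z$ has an affine paving. Then
$$\Hh=\bigoplus_i\Hom(\mu_*\un,\mu_*\un(i)[2i])=\CH_*(Z)$$
is a finite-dimensional $\Q$-algebra, and it is a rational form of the $\Ext$-algebra of the direct image sheaf. The decomposition theorem identifies $\Hh$ modulo its radical. There, the dual Lefschetz operator is the unique solution of a linear equation with rational coefficients, so it comes from a cycle. Lifting idempotents gives a decomposition of $\mu_*\un$, which we restrict to a smooth fiber.

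In Section \ref{sec:springer} we apply this to Springer data. In Section \ref{sec:fano} we treat Fano schemes. The task there is to show that a class with finite monodromy is invariant. We construct a single differential form with a pole of small order whose derivatives generate the relevant cohomology.

\subsection{Relation to earlier work}
Besides the classical cases in \cite{Kle68}, the Lefschetz standard conjecture is known, for example, for uniruled threefolds, unirational fourfolds and various moduli spaces of sheaves \cite{Ara06}, for hyper-K\"ahler varieties of $K3^{[n]}$-type \cite{CM13} and for Fano schemes of lines on cubics \cite{Lat17}. See \cite{JS26,MR26} for recent further cases. We are not aware of an earlier result for arbitrary Fano schemes or arbitrary homogeneous bundles.

The cellularity of $Z$ and its use to control $\mu_!\un$ are taken from \cite{Ebe24}. The sheaf-theoretic description of convolution algebras is in \cite{CG97}. The earlier motivic Springer theory of \cite{ES22} assumes that the fibers have pure Tate motives, which fails in our examples. Motivic lifts of the decomposition theorem were conjectured by Corti--Hanamura \cite{CH00} and constructed for semismall maps in \cite{dCM04}. A relative Lefschetz standard conjecture is studied for Lagrangian fibrations in \cite{ACLS}. Studying cycles through the fiber square of a universal family goes back to Voisin \cite{Voi13}, and stratifications of such squares by projective bundles are used in \cite{FLV19}.

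For Fano schemes, Debarre--Manivel \cite{DM98} proved a Lefschetz theorem in low degrees. Jiang \cite{Jia12} determined the very general Picard number, which is the degree two case of Theorem \ref{thm:NL}. Chen--Vilonen--Xue \cite{CVX17} computed the cohomology for two quadrics by a Fourier transform, and our use of the dual space is in the same spirit. We also use Griffiths' residues \cite{Gri69} and the Cayley trick \cite{Ter90}.

\subsection{Further directions}
Every projective variety is the zero scheme of a section of some $\Oo(m)^{\oplus c}$ on projective space. So removing the hypothesis on the dimension from our first theorem would amount to the full Lefschetz standard conjecture. We make no claim in this direction, nor about the Hodge conjecture for special Fano schemes. For a very general zero locus of any other globally generated homogeneous bundle, Theorem \ref{thm:main} reduces the Hodge conjecture to classes with finite non-trivial monodromy. It would be interesting to classify the bundles for which these exist.

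\section{Categories of motives and sheaves}
This section fixes notation and records the results on motives and perverse sheaves that we use.

\subsection{Motives}
Varieties are separated and of finite type over an algebraically closed field $k$. Chow groups have rational coefficients. We write $\DM(S)$ for the category of constructible motives over $S$ with rational coefficients. It is idempotent complete and has the six functors, see \cite{CD19}. We abbreviate $M\{i\}=M(i)[2i]$.

For a variety $f\colon Z\to\operatorname{Spec}k$, let $\mathbb{D}_Z=f^!\un$. Then
\begin{equation}\label{eq:chow}
\CH_i(Z)=\Hom(\un,\mathbb{D}_Z\{-i\}),
\end{equation}
see \cite{Jin16}. If $Z$ is smooth of dimension $n$, then $\mathbb{D}_Z=\un\{n\}$. If $Z$ is smooth and projective, we put $h(Z)=f_*\un$. The summands of sums of objects $h(Z)\{i\}$ form the category of Chow motives.

\subsection{Realization and the decomposition theorem}\label{sec:real}
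We use either $\ell$-adic sheaves with coefficients $\E=\overline{\Q}_\ell$ for a prime $\ell\neq\operatorname{char}k$, or, if $k=\C$, Betti sheaves with coefficients $\E=\C$. Tate twists of sheaves are trivialized. There is a realization functor $\DM(S)\to D^b_c(S,\E)$ that commutes with the six functors, see \cite{Ayo10,CD16}. On \eqref{eq:chow} it induces the cycle class map to Borel--Moore homology.

Let $\mu\colon X\to S$ be projective, with $X$ smooth and irreducible of dimension $n$. Let $L$ be the first Chern class of a relatively ample line bundle. Put $K=\mu_*\E[n]$ and let $\Pp_a$ be its $a$-th perverse cohomology sheaf. The decomposition theorem and the relative hard Lefschetz theorem \cite[\S\S5.4, 6.1, 6.2]{BBD82} state that the $\Pp_a$ are semisimple and that
\begin{equation}\label{eq:BBD}
K\cong\bigoplus_a\Pp_a[-a],\qquad L^a\colon\Pp_{-a}\xrightarrow{\ \sim\ }\Pp_a\quad(a\geq0).
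\end{equation}
If $\mu$ is smooth of relative dimension $d$ over a smooth open subset $S^\circ$, then
\begin{equation}\label{eq:lisse}
\Pp_a|_{S^\circ}=(R^{d+a}\mu_*\E)|_{S^\circ}[\dim S^\circ].
\end{equation}

\subsection{The standard conjectures}
The Lefschetz standard conjecture for a smooth projective variety asks for cycles with rational coefficients that induce the inverses of the maps $L^a$. It does not depend on $L$ and is stable under products. In characteristic zero it implies the other standard conjectures, see \cite{Kle68,Kle94}.

\section{Cellularity and formality}\label{sec:cellularity}
We show that a cellular fiber square makes the isomorphisms \eqref{eq:BBD} motivic, and we draw consequences for smooth fibers. Throughout, $S$ is smooth and irreducible, and $\mu\colon X\to S$ and $\mu'\colon X'\to S$ are projective maps from smooth irreducible varieties of dimensions $n$ and $n'$.

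\subsection{Property $(C)$}
We use a non-equivariant form of the cellularity condition of \cite{Ebe24}.
\begin{definition}
A variety has \emph{property $(C)$} if it has a finite filtration by closed subsets whose successive differences are affine spaces.
\end{definition}
\begin{lemma}\label{lem:cellular}
If $Z$ has property $(C)$, then $\CH_*(Z)$ is finite-dimensional and the cycle class map $\CH_*(Z)\otimes\E\to H^{BM}_*(Z,\E)$ is bijective.
\end{lemma}
\begin{proof}
By induction on the filtration, the localization sequences show that the closures of the cells span $\CH_*(Z)$, that the odd Borel--Moore homology vanishes, and that the classes of these closures form a basis of the even part.
\end{proof}

\subsection{Springer motives and correspondences}
The next statement is the Chow-theoretic counterpart of the computation of mapping spaces in \cite[Section 3]{Ebe24}.
\begin{proposition}\label{prop:formality}
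Assume that $Z=X\times_SX'$ has property $(C)$. Then $\bigoplus_i\Hom(\mu_*\un,\mu'_*\un\{i\})$ is finite-dimensional, and realization induces an isomorphism
$$\bigoplus_i\Hom(\mu_*\un,\mu'_*\un\{i\})\otimes\E\xrightarrow{\ \sim\ }\bigoplus_m\Hom(\mu_*\E,\mu'_*\E[m]).$$
\end{proposition}
\begin{proof}
Let $p_2\colon Z\to X'$ be the projection. Using $\mu_*=\mu_!$, base change and the smoothness of $X'$, we get
$$\Hom(\mu_*\un,\mu'_*\un\{i\})=\Hom(\un_Z,p_2^!\un\{i\})=\Hom(\un_Z,\mathbb{D}_Z\{i-n'\})=\CH_{n'-i}(Z).$$
The same computation for sheaves gives $H^{BM}_{2n'-m}(Z,\E)$. The two computations are compatible with realization, so Lemma \ref{lem:cellular} applies.
\end{proof}

\subsection{The motivic decomposition theorem}
Let $M=\mu_*\un$. The \emph{Hecke algebra} of $\mu$ is the graded $\Q$-algebra
$$\Hh=\bigoplus_i\Hh^i,\qquad\Hh^i=\Hom(M,M\{i\}).$$
Multiplication by the relatively ample class defines an element $L\in\Hh^1$.
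\begin{theorem}\label{thm:decomposition}
Assume that $X\times_SX$ has property $(C)$. Then there is a decomposition $M=\bigoplus_aM_a$ in $\DM(S)$ such that
\begin{enumerate}
\item the realization of $M_a[n]$ is $\Pp_a[-a]$, and
\item for $a\geq0$, the component $M_{-a}\to M_a\{a\}$ of $L^a$ is an isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
We first determine the radical of $\Hh$. Let $\Pp=\bigoplus_a\Pp_a$. By Proposition \ref{prop:formality} and \eqref{eq:BBD},
$$\Hh\otimes\E\cong\bigoplus_{m\geq0}\Ext^m(\Pp,\Pp).$$
The terms with $m>0$ form a nilpotent ideal. The quotient map to $\End(\Pp)$ is given by taking perverse cohomology, and $\End(\Pp)$ is a semisimple algebra. So this ideal is the radical. In characteristic zero, the radical of a finite-dimensional algebra commutes with field extensions. Hence $\rad\Hh$ is a graded ideal, and $\overline\Hh=\Hh/\rad\Hh$ satisfies
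$$\overline\Hh\otimes\E=\End(\Pp),\qquad\overline\Hh{}^i\otimes\E=\bigoplus_a\Hom(\Pp_a,\Pp_{a+2i}).$$

Next, let $\theta\in\End(\Pp)$ act on $\Pp_a$ by $a$. We claim that $\theta\in\overline\Hh{}^0$. By relative hard Lefschetz, there is $\Lambda\in\overline\Hh{}^{-1}\otimes\E$ such that $(L,\theta,\Lambda)$ is an $\mathfrak{sl}_2$-triple. Under the adjoint action, $\overline\Hh{}^i\otimes\E$ is the space of weight $2i$. Therefore
$$(\ad L)^2\colon\overline\Hh{}^{-1}\to\overline\Hh{}^{1}$$
is bijective after tensoring with $\E$, and hence bijective. Since $(\ad L)^2\Lambda=-2L$, the element $\Lambda$ lies in $\overline\Hh{}^{-1}$. So $\theta=[L,\Lambda]$ lies in $\overline\Hh{}^0$.

The projectors $e_a$ onto the $\Pp_a$ are polynomials in $\theta$ with rational coefficients, so they lie in $\overline\Hh{}^0$. As the kernel of $\Hh^0\to\overline\Hh{}^0$ is nilpotent, they lift to orthogonal idempotents $\pi_a\in\Hh^0$ with sum $1$. Let $M_a$ be the image of $\pi_a$. The only perverse cohomology of the realization of $M_a[n]$ is $\Pp_a$, in degree $a$. This shows (1).

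For (2), let $u=\pi_aL^a\pi_{-a}$, with image $\bar u$ in $\overline\Hh$. The linear equations
$$y\bar u=e_{-a},\qquad\bar uy=e_a,\qquad y\in e_{-a}\overline\Hh{}^{-a}e_a$$
have a solution over $\E$ by \eqref{eq:BBD}, and hence one over $\Q$. Lift it to $\tilde y\in\pi_{-a}\Hh^{-a}\pi_a$. Then $\tilde yu$ and $u\tilde y$ differ from the identities of $M_{-a}$ and $M_a$ by nilpotent endomorphisms. So both are invertible, and $u$ is an isomorphism.
\end{proof}

\subsection{Smooth fibers}
Let $S^\circ\subset S$ be an open subset over which $\mu$ is smooth, of relative dimension $d$. Let $i_s$ be the inclusion of a point $s\in S^\circ(k)$ and $X_s$ the fiber. By proper base change, $i_s^*M=h(X_s)$.
\begin{theorem}\label{thm:fiber}
Assume that $X\times_SX$ has property $(C)$. Then $h(X_s)=\bigoplus_{i=0}^{2d}h^i$, where $h^i$ has cohomology $H^i(X_s)$ and $L^a$ induces isomorphisms $h^{d-a}\to h^{d+a}\{a\}$ for $0\leq a\leq d$. In particular, $X_s$ satisfies the Lefschetz standard conjecture.
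\end{theorem}
\begin{proof}
Put $h^{d+a}=i_s^*M_a$. By Theorem \ref{thm:decomposition} and \eqref{eq:lisse}, its cohomology is $H^{d+a}(X_s)$, and $L^a$ induces the stated isomorphism for every $a\geq0$. If $a>d$, then $L^a=0$ in $\CH^a(X_s)$, so $h^{d\pm a}=0$.

For $a\leq d$, the inverse isomorphism is a morphism of Chow motives. Extended by zero, it is an element of $\CH^{d-a}(X_s\times X_s)$ that induces the inverse of $L^a\colon H^{d-a}(X_s)\to H^{d+a}(X_s)$.
\end{proof}
\begin{proposition}\label{prop:invariants}
Assume that $X\times_SX'$ has property $(C)$ and that $\mu'$ is also smooth over $S^\circ$. Then every $\pi_1(S^\circ,s)$-equivariant linear map $H^*(X_s)\to H^*(X'_s)$ is an $\E$-linear combination of the maps induced by $i_s^*\gamma$, for $\gamma\in\Hom(\mu_*\un,\mu'_*\un\{i\})$. In particular, it is a combination of algebraic correspondences.
\end{proposition}
\begin{proof}
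Denote by $K'$ and $\Pp'_b$ the objects of Section \ref{sec:real} for $\mu'$. By \eqref{eq:lisse}, each homogeneous component of the given map is a morphism $\Pp_a|_{S^\circ}\to\Pp'_b|_{S^\circ}$. Since $\Pp_a$ and $\Pp_b'$ are semisimple, each is the direct sum of the intermediate extension of its restriction and a sheaf supported outside $S^\circ$. So the morphism extends to $S$. By \eqref{eq:BBD}, it is then induced by a morphism $K\to K'[b-a]$. Now apply Proposition \ref{prop:formality}.
\end{proof}

\section{Springer theory and the standard conjectures}\label{sec:springer}
We verify property $(C)$ for Springer data and obtain the first theorem of the introduction.

\subsection{Springer datum}
Let $G\supset B$ be a connected reductive group with a Borel subgroup. Following \cite{Ebe24}, a \emph{Springer datum} consists of a representation $V$ of $G$, finitely many parabolic subgroups $P_i\supset B$ and $P_i$-stable subspaces $U_i\subset V$. It defines smooth varieties and projective maps
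$$X^i=\{(gP_i,v)\in G/P_i\times V\mid v\in gU_i\},\qquad\mu^i\colon X^i\to V.$$
The fiber $X^i_v$ is the zero scheme of the section of $G\times^{P_i}(V/U_i)$ defined by $v$. Its \emph{expected dimension} is $\dim X^i-\dim V$.

The following lemma is a variant of the one in \cite[Section 4.1]{Ebe24}.
\begin{lemma}\label{lem:steinberg}
The Steinberg varieties $Z^{i,j}=X^i\times_VX^j$ have property $(C)$.
\end{lemma}
\begin{proof}
Write the Schubert cells of $G/P_i$ and $G/P_j$ as $N_u\dot uP_i/P_i$ and $N_w\dot wP_j/P_j$. Here $N_u$ and $N_w$ are unipotent subgroups of $B$ that map isomorphically onto the cells. The images of the embeddings
$$N_u\times N_w\times(U_i\cap\dot wU_j)\to Z^{i,j},\qquad(x,y,v)\mapsto(x\dot uP_i,\;x\dot uy\dot wP_j,\;x\dot uyv)$$
partition $Z^{i,j}$ into affine spaces, because $yU_i=U_i$. Order them first by the double coset $P_i\dot wP_j$, then by $u$ and then by $w$, each time refining the closure order. This gives the required filtration.
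\end{proof}

\subsection{The standard conjectures for a Springer datum}
Suppose that $X^i_v$ is smooth of expected dimension, or empty. A map of smooth varieties is flat along a fiber of expected dimension, so $\mu^i$ is smooth along $X^i_v$. Being proper, it is smooth over a neighborhood of $v$. We call $v$ \emph{regular} if this holds for all $i$, and let $V^\circ$ be an open set of regular points containing $v$.
\begin{theorem}\label{thm:main}
Let $v$ be a regular point of a Springer datum.
\begin{enumerate}
\item The conclusions of Theorem \ref{thm:fiber} hold for $X_v^i$. In particular, $X^i_v$ satisfies the Lefschetz standard conjecture.
\item Every $\pi_1(V^\circ,v)$-equivariant map $H^*(X^i_v)\to H^*(X^j_v)$ is a linear combination of algebraic correspondences.
\item Every $\pi_1(V^\circ,v)$-invariant class in $H^*(X^i_v)$ is a linear combination of restrictions of Schubert classes of $G/P_i$.
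\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{lem:steinberg}, parts (1) and (2) follow from Theorem \ref{thm:fiber} and Proposition \ref{prop:invariants}. For (3), add the pair $(G,V)$ to the datum; its Springer map is the identity of $V$. By Proposition \ref{prop:invariants}, the invariant classes come from
$$\Hom(\un,\mu^i_*\un\{m\})=\CH^m(X^i)=\CH^m(G/P_i),$$
where we use that $X^i$ is a vector bundle over $G/P_i$.
\end{proof}
\begin{example}\label{ex:main}
Let $E$ be a globally generated $G$-equivariant vector bundle on $G/P$. Take $V=H^0(G/P,E)$, and let $U$ be the space of sections that vanish at the base point. Then $E=G\times^P(V/U)$, so the fibers $X_v$ are the zero schemes of all sections of $E$. This proves the first theorem of the introduction.
\end{example}
\begin{example}
The fibers $X_v^i$ are the Hessenberg varieties of \cite{GKM06}. If $V$ is the space of representations of a quiver with a fixed dimension vector, and $U$ consists of those that preserve a fixed graded subspace, then they are the quiver Grassmannians. In characteristic zero a general $v$ is regular. So the standard conjectures hold for all quiver Grassmannians of a general representation of any quiver.
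\end{example}

\section{Fano schemes and the Hodge conjecture}\label{sec:fano}
We now let $k=\E=\C$ and determine the Hodge classes on very general Fano schemes.

\subsection{Fano schemes}
Let $W=\C^N$, fix degrees $d_1,\dots,d_s\geq2$, and put $V=\bigoplus_i\Sym^{d_i}W^*$. For $1\leq j<N$, let $\Ss$ be the tautological subbundle on $Y_j=\Gr(j,W)$ and put
$$E_j=\bigoplus_i\Sym^{d_i}\Ss^*,\qquad c_j=\operatorname{rk}E_j,\qquad\delta_j=j(N-j)-c_j.$$
An element $f\in V$ defines a section of $E_j$. Its zero scheme $F_j(f)$ is the Fano scheme of $(j-1)$-planes on $\{f=0\}\subset\PP(W)$, and has expected dimension $\delta_j$. The quotient $\delta_j/j$ is strictly decreasing in $j$. So $\delta_r>0$ implies $\delta_j>0$ for all $j\leq r$.

The $F_j(f)$ are the fibers of a Springer datum for $\operatorname{GL}(W)$. Let $V^\circ$ be its dense open set of non-zero regular points. The groups $H^*(F_j(f))$ form semisimple local systems $H^*(F_j)$ on $V^\circ$. A \emph{constituent} of a local system is an irreducible subquotient. We consider the following condition.
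\begin{itemize}
\item[$(*)$] The general $\{f=0\}$ is not a quadric, an even-dimensional intersection of two quadrics or a cubic surface.
\end{itemize}
\begin{theorem}\label{thm:NL}
Assume $(*)$ and $\delta_r>0$. Then every constituent of $H^*(F_r)$ with finite monodromy is trivial. For very general $f$, every Hodge class on $F_r(f)$ is restricted from $Y_r$.
\end{theorem}

\subsection{Passing to the dual space}
Let $\PP$ be the space of lines in $V^*=\bigoplus_i\Sym^{d_i}W$. Let $Q_j\to Y_j$ be the bundle of lines in $E_j^*\subset V^*\otimes\Oo$, and $\varpi_j\colon Q_j\to\PP$ the natural map. We have $n_j:=\dim Q_j=\delta_j+2c_j-1$.

For $f\in V^\circ$, let $A_f\subset\PP$ be the complement of the hyperplane defined by $f$, and let $\Omega_j(f)=\varpi_j^{-1}(A_f)$. The complement of $\Omega_j(f)$ in $Q_j$ is the zero divisor of $f\in H^0(Q_j,\Oo(1))$. This divisor is smooth, because the section $f$ of $E_j$ is transverse to the zero section. So the groups $H^*(\Omega_j(f))$ form local systems $H^*(\Omega_j)$ on $V^\circ$.

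The projection $\Omega_j(f)\to Y_j\setminus F_j(f)$ is a fibration in affine spaces. Hence the Gysin sequence reads
\begin{equation}\label{eq:gysin}
H^{n_j+t}(Y_j)\to H^{n_j+t}(\Omega_j)\xrightarrow{\ \Res\ }H^{\delta_j+t}(F_j)(-c_j)\to H^{n_j+t+1}(Y_j).
\end{equation}
It is an exact sequence of local systems and, on each fiber, of mixed Hodge structures. The outer terms are constant. So the two inner terms have the same non-trivial constituents.

For $\varphi\in V^*$, let $\supp\varphi$ be the smallest subspace $\Pi\subset W$ with $\varphi\in\bigoplus_i\Sym^{d_i}\Pi$. It is spanned by the derivatives of order $d_i-1$ of the components $\varphi_i$. The image of $\varpi_j$ is
$$\Sigma_j=\{[\varphi]\mid\dim\supp\varphi\leq j\}.$$
Write $\IC_j$ for its intersection complex with constant coefficients.
\begin{lemma}\label{lem:dual}
The map $\varpi_j$ is birational onto $\Sigma_j$. The complex $\varpi_{j*}\C[n_j]$ is the direct sum of $\IC_j$ and of shifts of copies of the $\IC_i$ with $i<j$.
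\end{lemma}
\begin{proof}
Let $\Sigma_i^\circ$ be the locus where $\dim\supp\varphi=i$. It is non-empty, since a sum of $d_1$-th powers of $i$ independent vectors has support of dimension $i$. The map $[\varphi]\mapsto(\supp\varphi,[\varphi])$ identifies $\Sigma_i^\circ$ with an open subset of $Q_i$. This gives the first claim.

Over $\Sigma_i^\circ$, the map $\varpi_j$ is a Grassmann bundle with fiber $\Gr(j-i,N-i)$. So the cohomology sheaves of $\varpi_{j*}\C$ are constant on each $\Sigma_i^\circ$, and the same holds for its direct summands. Hence each simple summand in the decomposition theorem is a shift of some $\IC_i$. Restricting to $\Sigma_j^\circ$ shows that $\IC_j$ occurs once, without a shift.
\end{proof}
Fix such decompositions. Pulling them back to $\{(x,f)\in\PP\times V^\circ\mid x\in A_f\}$ and pushing forward to $V^\circ$ gives decompositions of local systems
\begin{equation}\label{eq:split}
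H^{n_j+t}(\Omega_j)=I_j^t\oplus\big(\text{a sum of systems }I_i^u\text{ with }i<j\big),
\end{equation}
where $I_i^u$ has fiber $H^u(A_f,\IC_i)$. Since $A_f$ is affine, Artin vanishing gives $I_i^u=0$ for $u>0$.

\subsection{Differential forms}
We first show that one non-zero form suffices to generate $I_j^0$. We then find a form with a pole of small order.
\begin{lemma}\label{lem:generate}
Let $f\in V^\circ$ and let $\eta$ be a non-zero regular $n_j$-form on $\Omega_j(f)$. Then the classes of the forms $g\eta$, for $g\in\Oo(A_f)$, project to a spanning set of $H^0(A_f,\IC_j)$.
\end{lemma}
\begin{proof}
Write $A=A_f$, $\Omega=\Omega_j(f)$ and $\varpi\colon\Omega\to A$. We use right $\mathcal{D}$-modules and the Riemann--Hilbert correspondence, see \cite{HTT08}. Let $\Mm$ be the simple $\mathcal{D}_A$-module corresponding to $\IC_j|_A$. The projection in Lemma \ref{lem:dual} corresponds to a morphism
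$$\varpi_+\omega_\Omega=R\varpi_*\big(\omega_\Omega\otimes^{\mathbb{L}}_{\mathcal{D}_\Omega}\mathcal{D}_{\Omega\to A}\big)\to\Mm.$$
Composing with the map defined by the section $1$ of $\mathcal{D}_{\Omega\to A}$ gives an $\Oo(A)$-linear map $\iota\colon\Gamma(\Omega,\omega_\Omega)\to\Gamma(A,\Mm)$.

Choose an open subset of $A$ that meets $\Sigma_j$ and over which $\varpi$ is a closed embedding. There $\varpi_+\omega_\Omega=\Mm$ and $\varpi_*\omega_\Omega\to\Mm$ is injective. Hence $\iota(\eta)\neq0$. As $\Mm$ is simple and $A$ is affine, it follows that $\Gamma(A,\Mm)=\iota(\eta)\cdot\mathcal{D}(A)$. Therefore the de Rham cohomology group
$$H^0(A,\IC_j)=\Gamma(A,\Mm)\otimes_{\mathcal{D}(A)}\Oo(A)$$
is spanned by the elements $\iota(\eta)\otimes g=\iota(g\eta)\otimes1$. By the compatibility of de Rham cohomology with direct images, $\iota(g\eta)\otimes1$ is the projection of the class of $g\eta$ in $H^{n_j}(\Omega)$.
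\end{proof}
\begin{lemma}\label{lem:hessian}
Assume $(*)$ and $\delta_j>0$. Then there is an integer $p\geq0$ with $2p<\delta_j$ and $H^0(Q_j,\omega_{Q_j}(c_j+p))\neq0$.
\end{lemma}
\begin{proof}
The bundle $\Sym^{d_i}\Ss^*$ has rank $\rho_i=\binom{d_i+j-1}{d_i}$ and determinant $\Oo(d_i\rho_i/j)$. Put
$$m=N-\sum_i\frac{d_i\rho_i}{j},\qquad\kappa=\sum_i\frac{(d_i-1)\rho_i}{j}-j,\qquad\text{so that}\quad\delta_j=j(m+\kappa).$$
Then $\omega_{Y_j}\otimes\det E_j=\Oo(-m)$, and the Euler sequence gives
$$H^0(Q_j,\omega_{Q_j}(c_j+p))=H^0(Y_j,\Sym^pE_j\otimes\Oo(-m)).$$
If $m\leq0$, take $p=0$. So assume $m>0$.

Fix $0\neq\xi\in W^*$. For $\Pi\in Y_j$ and $\varphi_1\in\Sym^{d_1}\Pi$, differentiating $d_1-2$ times in the direction $\xi$ gives an element of $\Sym^2\Pi$. Its determinant, the Hessian of $\varphi_1$ at $\xi$, lies in $(\det\Pi)^{\otimes2}$ and has degree $j$ in $\varphi_1$. If $\xi|_\Pi\neq0$, the differentiation map is surjective. So the Hessian is a non-zero section of $\Sym^jE_j\otimes\Oo(-2)$.

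Take its $\lceil m/2\rceil$-th power, and multiply by a Pl\"ucker coordinate if $m$ is odd. This gives a non-zero section with $p=j\lceil m/2\rceil$. The inequality $2p<\delta_j$ holds if $\kappa>1$, or if $\kappa>0$ and $m$ is even.

The term $(d_i-1)\rho_i/j$ increases with $d_i$. For $d_i=2,3,4$ it equals
$$\frac{j+1}{2},\qquad\frac{(j+1)(j+2)}{3},\qquad\frac{(j+1)(j+2)(j+3)}{8}.$$
It follows that $\kappa\geq2$, except for one quadric, two quadrics, or one cubic with $j=1$. The first case is excluded by $(*)$. In the second, $\kappa=1$ and $m=N-2(j+1)$, which is even by $(*)$.

In the third case $E_1=\Oo(3)$, $m=N-3$ and $\delta_1=m+1$, and $m\geq2$ by $(*)$. Here we take $p=\lceil m/3\rceil$ instead. Then $2p\leq(2m+4)/3<m+1$.
\end{proof}

\subsection{Finite monodromy}
We can now compare Hodge types with monodromy.
\begin{proof}[Proof of Theorem \ref{thm:NL}]
Suppose that the first statement fails. Let $j\leq r$ be minimal such that $H^*(F_j)$ has a non-trivial constituent $\chi$ with finite monodromy. Abbreviate $\delta=\delta_j>0$, $c=c_j$ and $n=n_j$.

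\emph{Step 1: $\chi$ occurs in middle degree.} By minimality, \eqref{eq:gysin} and \eqref{eq:split}, $\chi$ is not a constituent of any $I_i^u$ with $i<j$. By hard Lefschetz, it occurs in $H^{\delta+t}(F_j)$ for some $t\geq0$. So it occurs in $I_j^t$, which forces $t=0$.

Let $H_\chi\neq0$ be the $\chi$-isotypic part of $H^\delta(F_j)$. Let
$$\Phi\colon H^n(\Omega_j)\to H_\chi$$
be the composition of $\Res$ with the isotypic projection. By \eqref{eq:gysin} it is surjective. It vanishes on the summands $I_i^u$ with $i<j$, so it factors through $I_j^0$.

\emph{Step 2: the Hodge filtration on $H_\chi$ is flat.} Let $H_{\mathrm{fin}}\subset H^\delta(F_j)$ be the sum of all irreducible subsystems with finite monodromy. It is the space of invariants of a normal subgroup of finite index in $\pi_1(V^\circ)$. Apply the theorem of the fixed part \cite[4.1.2]{Del71} on the corresponding finite cover. It shows that $H_{\mathrm{fin}}$ is a sub-variation of Hodge structure whose Hodge components are flat subbundles.

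The orthogonal complement of $H_{\mathrm{fin}}$ for a polarization is the sum of the remaining isotypic parts. Hence the projection to $H_\chi$ preserves the Hodge filtration $\Fil$, and each $H_\chi\cap\Fil^a$ is a flat subbundle.

\emph{Step 3: a generating section.} Choose $p$ and $0\neq\alpha\in H^0(Q_j,\omega_{Q_j}(c+p))$ as in Lemma \ref{lem:hessian}. Then
$$\sigma(f)=[\alpha/f^{c+p}]\in H^n(\Omega_j(f))$$
is a holomorphic section over $V^\circ$. An $n$-form with a pole of order at most $a$ along a smooth divisor has its class in $\Fil^{n+1-a}$, see \cite[3.1.11]{Del71}. The map $\Res$ lowers the index of the filtration by $c$, and $n+1-2c=\delta$. So $\Phi(\sigma)$ is a section of $H_\chi\cap\Fil^{\delta-p}$. By Step 2, so are all its derivatives for the Gauss--Manin connection.

The derivative of $\sigma$ in the directions $v_1,\dots,v_b\in V$ is a non-zero multiple of
$$\Big[\frac{v_1\cdots v_b}{f^b}\cdot\frac{\alpha}{f^{c+p}}\Big].$$
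The functions $v_1\cdots v_b/f^b$ span $\Oo(A_f)$. By Lemma \ref{lem:generate} and Step 1, the derivatives of $\Phi(\sigma)$ therefore span every fiber of $H_\chi$. We conclude that $H_\chi\subset\Fil^{\delta-p}$.

\emph{Step 4: conclusion.} The same argument applies to the complex conjugate $\bar\chi$. Since $H_\chi=\overline{H_{\bar\chi}}$, we obtain
$$H_\chi\subset\Fil^{\delta-p}\cap\overline{\Fil^{\delta-p}}.$$
The right side is zero in a Hodge structure of weight $\delta$, because $2(\delta-p)>\delta$. This contradiction proves the first statement.

For $f$ outside a countable union of proper closed subvarieties, the Hodge classes on $F_r(f)$ are fixed by a subgroup of finite index in $\pi_1(V^\circ,f)$, see \cite[7.5]{Del72} and \cite{CDK95}. By the first statement and semisimplicity, they are invariant. By Theorem \ref{thm:main}(3), they are complex, and hence rational, combinations of restricted Schubert classes.
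\end{proof}

\subsection{The Hodge conjecture}
It remains to treat the cases excluded by $(*)$.
\begin{theorem}\label{thm:hodge}
For all $N$, all degrees $d_1,\dots,d_s$ and all $r$, the Hodge conjecture holds for $F_r(f)$ when $f$ is very general.
\end{theorem}
\begin{proof}
If $\delta_r\leq0$, then $F_r(f)$ is finite. So let $\delta_r>0$. If $(*)$ holds, apply Theorem \ref{thm:NL}. For a smooth quadric, the components of $F_r(f)$ are flag varieties. For a cubic surface we have $r=1$, and the Lefschetz $(1,1)$-theorem applies.

There remain two quadrics with $N=2g+1$. Then $\delta_j=2j(g-j)$, so $r<g$ and $F_g(f)$ is finite. Moreover $\dim\Sigma_j=2j(g+1)-1$. For $j\leq g$, the fibers of $\varpi_g$ over $\Sigma_j^\circ$ have dimension $(g-j)(g+1)$, which is half the codimension of $\Sigma_j$ in $\Sigma_g$. So $\varpi_{g*}\C[n_g]$ is perverse, and its stalks on $\Sigma_j^\circ$ are non-zero in degree $-\dim\Sigma_j$. By the support conditions for intersection complexes, $\IC_j$ is a summand for every $j\leq g$.

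By \eqref{eq:gysin} and \eqref{eq:split}, every non-trivial constituent of $H^*(F_r)$ thus occurs in $H^*(\Omega_g)$, and hence in $H^0(F_g)$. So $H^*(F_r(f))$ is spanned by invariant classes and by images of equivariant maps from $H^0(F_g(f))$. By Theorem \ref{thm:main}(2) and (3), it is spanned by algebraic classes.
\end{proof}

\begin{thebibliography}{GKM06}
\bibitem[ACLS]{ACLS} G. Ancona, M. Cavicchi, R. Laterveer and G. Sacc\`a, \emph{Relative and absolute Lefschetz standard conjectures for some Lagrangian fibrations}, preprint (2023).
\bibitem[Ara06]{Ara06} D. Arapura, \emph{Motivation for Hodge cycles}, Adv. Math. 207 (2006).
\bibitem[Ayo10]{Ayo10} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).
\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
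\bibitem[CD16]{CD16} D.-C. Cisinski and F. D\'eglise, \emph{\'Etale motives}, Compos. Math. 152 (2016).
\bibitem[CD19]{CD19} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer (2019).
\bibitem[CDK95]{CDK95} E. Cattani, P. Deligne and A. Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).
\bibitem[CG97]{CG97} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser (1997).
\bibitem[CH00]{CH00} A. Corti and M. Hanamura, \emph{Motivic decomposition and intersection Chow groups I}, Duke Math. J. 103 (2000).
\bibitem[CM13]{CM13} F. Charles and E. Markman, \emph{The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces}, Compos. Math. 149 (2013).
\bibitem[CVX17]{CVX17} T.-H. Chen, K. Vilonen and T. Xue, \emph{On the cohomology of Fano varieties and the Springer correspondence}, Adv. Math. 318 (2017).
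\bibitem[dCM04]{dCM04} M. A. de Cataldo and L. Migliorini, \emph{The Chow motive of semismall resolutions}, Math. Res. Lett. 11 (2004).
\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[Del72]{Del72} P. Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).
\bibitem[DM98]{DM98} O. Debarre and L. Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. 312 (1998).
\bibitem[Ebe24]{Ebe24} J. N. Eberhardt, \emph{K-motives, Springer theory and the local Langlands correspondence}, arXiv preprint (2024).
\bibitem[ES22]{ES22} J. N. Eberhardt and C. Stroppel, \emph{Motivic Springer theory}, Indag. Math. 33 (2022).
\bibitem[FLV19]{FLV19} L. Fu, R. Laterveer and C. Vial, \emph{The generalized Franchetta conjecture for some hyper-K\"ahler varieties}, J. Math. Pures Appl. 130 (2019).
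\bibitem[GKM06]{GKM06} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006).
\bibitem[Gri69]{Gri69} P. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969).
\bibitem[HTT08]{HTT08} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{D-modules, perverse sheaves, and representation theory}, Birkh\"auser (2008).
\bibitem[Jia12]{Jia12} Z. Jiang, \emph{A Noether--Lefschetz theorem for varieties of $r$-planes in complete intersections}, Nagoya Math. J. 206 (2012).
\bibitem[Jin16]{Jin16} F. Jin, \emph{Borel--Moore motivic homology and weight structure on mixed motives}, Math. Z. 283 (2016).
\bibitem[JS26]{JS26} L. Ji and F. Suzuki, \emph{Motivic classes of Fano schemes of lines on intersections of two quadrics}, arXiv:2609.36233.
\bibitem[Kle68]{Kle68} S. Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland (1968).
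\bibitem[Kle94]{Kle94} S. Kleiman, \emph{The standard conjectures}, in: Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994).
\bibitem[Lat17]{Lat17} R. Laterveer, \emph{A remark on the motive of the Fano variety of lines of a cubic}, Ann. Math. Qu\'e. 41 (2017).
\bibitem[MR26]{MR26} P. Montero and I. Rosas-Soto, \emph{Algebraic cycles on some Fano varieties. Part II: Hodge structures of level one}, arXiv:2611.35061.
\bibitem[Ter90]{Ter90} T. Terasoma, \emph{Infinitesimal variation of Hodge structures and the weak global Torelli theorem for complete intersections}, Ann. of Math. 132 (1990).
\bibitem[Voi13]{Voi13} C. Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\end{thebibliography}

\end{document}
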